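\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}{Definition}[section]

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Ag}{\mathcal{A}_g}
\newcommand{\Gen}{\mathcal{G}}
\newcommand{\Cg}{\mathcal{C}}
\newcommand{\No}{\mathrm{N}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fs}{\mathfrak{s}}
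\newcommand{\Df}{\mathfrak{D}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Non-Escape of Mass for CM Points on Siegel Modular Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
By a theorem of Duke, the Galois orbits of complex multiplication (CM) points equidistribute on the modular curve. In particular they do not drift into the cusp. Equidistribution is also conjectured on the Siegel modular variety $\Ag$, where the subconvexity method needs control of the totally real subfield of the CM field. This paper proves non-escape of mass with no condition on that subfield. The result covers all simple abelian surfaces with CM by a maximal order and, for every $g\ge2$, all abelian varieties with CM by the maximal order of a Weyl CM field. It is unconditional and effective. As a consequence, the matrix lemma holds for these varieties with a constant in place of the Faltings height, and the Weil heights of their moduli are proportional to their Faltings heights up to a bounded error.
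\end{abstract}

\section{Introduction}

The modular curve $\mathcal{A}_1$ parametrizes elliptic curves, and a point is near its cusp when the period lattice has a short vector. Duke \cite{Duke} proved that the Galois orbits of CM points equidistribute as the discriminant grows. Part of this statement is that no mass escapes: a large compact set contains almost all of each orbit.

The Siegel modular variety $\Ag$ parametrizes principally polarized abelian varieties $A$ of dimension $g$. The polarization gives a Hermitian norm $\|\cdot\|$ on the period lattice $H_1(A,\Z)$. Put
$$\ell(A)=\min_{v\ne0}\|v\|^2,\qquad n(A,t)=\#\{v\in H_1(A,\Z)\mid 0<\|v\|^2\le t\}.$$
By Mahler's criterion, the sets $\{\ell\ge t\}$ are compact and exhaust $\Ag(\C)$. Zhang \cite{Zhang} conjectured that the Galois orbits of a strict sequence of CM points equidistribute. A necessary first step is to show that $\ell$ is rarely small on an orbit.

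Let $K$ be the CM field and $F$ its maximal totally real subfield. When $F$ is fixed, the CM points lie on finitely many Hilbert modular varieties. Equidistribution of their torus orbits then follows from the work of Zhang \cite{Zhang}, Cohen \cite{Cohen} and Clozel and Ullmo \cite{CU}, together with the subconvexity bounds of Venkatesh \cite{Ven} and Michel and Venkatesh \cite{MV}. These bounds save a power of the relative discriminant of $K/F$, so they are useful only when the discriminant of $F$ is small in comparison. Habegger and Pazuki \cite{HP}, for instance, use them to control the cusp of $\mathcal{A}_2$ with $F$ fixed. To our knowledge, non-escape of mass with $F$ unrestricted was not known for any $g\ge2$.

In this paper we let $F$ vary freely. Suppose that $A$ has CM by the maximal order of $K$, and that either $A$ is a simple surface or $K$ is a Weyl CM field of degree $2g\ge4$. The latter means that the normal closure of $K$ has the largest possible Galois group, $\{\pm1\}^g\rtimes S_g$ (see \cite{CO}). Let $D$ be the absolute value of the discriminant of $K$, and let $k$ be a number field over which $A$ and its polarization are defined. We prove in Theorem \ref{Main} that
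\begin{equation}\label{IntroMain}
\frac1{[k:\Q]}\sum_{\sigma:k\to\C}n(A^\sigma,t)\le C\left(t^g+tD^{-\delta}\right)\qquad(0<t\le1),
\end{equation}
where $C$ and $\delta>0$ are effective and depend only on $g$. Hence no mass escapes. No prime is required to split in $K$, and no hypothesis on zeros of $L$-functions is made.

The proof starts from the classical fact that the average of a theta series over a genus of CM points is an Eisenstein series of weight one. The same fact underlies the formulas of Gross and Zagier \cite{GZ} and Schofer \cite{Sch} for CM values of modular functions. It bounds the left side of (\ref{IntroMain}) by a sum of ideal-counting coefficients $r(\fm)$ over the points of a lattice in $F$. We bound this sum with a sieve, which needs three facts. First, the lattice is fine in every direction, because any nonzero vector of its dual generates $K$. Second, the genus characters oscillate on it, which we show by the $q$-analogue of van der Corput's method \cite{HB}. Third, the $L$-function of $K/F$ has no exceptional zero, by a theorem of Stark \cite{Stark}.

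Counting short vectors to control torus orbits is the approach of Einsiedler, Lindenstrauss, Michel and Venkatesh \cite{ELMV}, who combine it with subconvexity. Khayutin \cite{Kha} used a sieve to study joint equidistribution of CM points, assuming the absence of exceptional zeros. The sieve argument itself goes back to Erd\H{o}s \cite{Erd} and Shiu \cite{Shiu}.

The estimate (\ref{IntroMain}) also controls unbounded functions. The matrix lemma of Masser \cite{Mas}, sharpened in \cite{Aut}, bounds the mean of $\ell(A^\sigma)^{-1}$ linearly in the Faltings height $h_F(A)$. For the varieties above we obtain
$$\frac1{[k:\Q]}\sum_{\sigma:k\to\C}\frac1{\ell(A^\sigma)}=O_g(1),$$
which is false for $g=1$. This removes the logarithmic error term from Faltings' comparison of heights \cite{Fal} at these points.

We do not prove equidistribution itself. We also do not treat non-maximal orders, or CM fields that have a proper CM subfield.

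\section{CM Points}

\subsection{Notation}

Throughout, $g\ge2$ and $K$ is a CM field of degree $2g$ \emph{with no proper CM subfield}. Let $F$ be its maximal totally real subfield, and let $D$ and $D_F$ be the absolute values of the two discriminants. Let $\fd$ be the relative discriminant of $K/F$, let $\omega$ be the number of primes dividing $\fd$, and let $\chi$ be the quadratic character of $K/F$. Differents are denoted by $\Df$ and absolute norms of ideals by $\No$. Set
$$X=(D/D_F)^{1/2},\qquad \kappa=\frac1{20g(2g-1)}.$$
Since $D=D_F^2\No\fd$, we have $D^{1/4}\le X\le D^{1/2}$.

For an integral ideal $\fm$ of $F$, let $r(\fm)$ be the number of integral ideals of $K$ with relative norm $\fm$. This function is multiplicative, with $r(\fp)=1+\chi(\fp)$ and $r(\fp^j)\le j+1$.

Implied constants depend only on $g$, and on $\eps$ when it appears. At most $g$ primes of $F$ lie over each rational prime, so the following estimates are uniform in $F$. For $2\le y\le y'$,
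\begin{equation}\label{Mertens}
\sum_{y<\No\fp\le y'}\frac1{\No\fp}\le g\log\frac{\log y'}{\log y}+O(1),\qquad\sum_{\No\fp\le y}\frac{\log\No\fp}{\No\fp}\ll\log y.
\end{equation}
Also $r(\fm)\ll\No\fm^\eps$ and $2^\omega\ll D^\eps$. The number of ideals of norm at most $D$ composed of primes dividing $\fd$ is at most $D^{\eps/2}\prod_{\fp\mid\fd}(1-\No\fp^{-\eps/2})^{-1}\ll D^\eps$.

\subsection{Genera}

We recall the description of CM points from \cite{Shi}. Consider principally polarized complex abelian varieties of dimension $g$ with an action of $\Oh_K$ on which the Rosati involution is complex conjugation. They are given by triples $(\Phi,\fa,\xi)$. Here $\Phi=\{\phi_1,\dots,\phi_g\}$ is a CM type, $\fa$ is a fractional ideal of $K$, and $\xi\in K$ satisfies
\begin{equation}\label{Principal}
\overline\xi=-\xi,\qquad \xi_i:=\mathrm{Im}\,\phi_i(\xi)>0,\qquad \xi\,\fa\overline\fa\,\Df_K=\Oh_K.
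\end{equation}
The variety is $\C^g/\Phi(\fa)$, and the norm of a period $v\in\fa$ is given by
\begin{equation}\label{Length}
\|v\|^2=2\sum_{i=1}^g\xi_i\,\phi_i(v\overline v).
\end{equation}
The triples isomorphic to $(\Phi,\fa,\xi)$ are the $(\Phi,x\fa,\xi/x\overline x)$ with $x\in K^\times$. We call an isomorphism class a \emph{CM point of $K$}. There are finitely many, and $\Gal(\overline\Q/\Q)$ permutes them.

Let $K^1=\{x\in K\mid x\overline x=1\}$. Let $\Cg$ be the group of fractional ideals $\fc$ with $\fc\overline\fc=\Oh_K$, modulo those generated by elements of $K^1$. It acts freely on the CM points by $\fc\cdot(\Phi,\fa,\xi)=(\Phi,\fc\fa,\xi)$. Prime factorization shows that the homomorphism
\begin{equation}\label{H90}
\Cl(K)\to\Cg,\qquad\fc\mapsto\fc/\overline\fc,
\end{equation}
is surjective.

\begin{defn}
A genus is an orbit of $\Cg$ on the CM points of $K$.
\end{defn}

\begin{lemma}\label{GenusSize}
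Every genus $\Gen$ satisfies $|\Gen|\gg2^{-\omega}XL(1,\chi)$.
\end{lemma}
\begin{proof}
The composite of (\ref{H90}) with the natural map $\Cg\to\Cl(K)$ has as kernel the group of classes fixed by conjugation. By Chevalley's ambiguous class number formula (Chapter 13, \S4 of \cite{Lang}), this group has order at most $2^{\omega+g-1}|\Cl(F)|$. Hence
$$|\Gen|=|\Cg|\gg2^{-\omega}|\Cl(K)|/|\Cl(F)|.$$
The analytic class number formula gives $|\Cl(K)|/|\Cl(F)|\ge(2\pi)^{-g}XL(1,\chi)$.
\end{proof}

\subsection{The Size of the Galois Orbits}

Let $M$ be the normal closure of $K$ in $\C$.

\begin{defn}
A CM type $\Phi$ of $K$ is admissible if there is $\gamma\in\Gal(M/\Q)$ such that $\gamma\Phi$ is obtained from $\Phi$ by conjugating exactly one of its elements.
\end{defn}

Every Galois conjugate of an admissible type is admissible. Section \ref{Examples} shows that the cases named in the introduction satisfy both this condition and our standing assumption on $K$.

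\begin{prop}\label{Orbit}
Let $P$ be a CM point of admissible type, with genus $\Gen$. The Galois orbit of $P$ contains at least $|\Gen|/(2g)!$ points of $\Gen$.
\end{prop}
\begin{proof}
Write $P=(\Phi,\fa,\xi)$, and let $\phi$ be the element of $\Phi$ that is not in $\gamma\Phi$. Regard $K$ as a subfield of $M$ through $\phi$. For a fractional ideal $\fs$ of $M$, let $\No_\Phi(\fs)$ be its reflex norm. This is the ideal of $K$ that extends to $\prod\tau^{-1}\fs$, the product being over the $\tau\in\Gal(M/\Q)$ with $\tau|_K\in\Phi$. By the main theorem of complex multiplication (Theorem 18.6 of \cite{Shi}), the point
$$(\Phi,\ \No_\Phi(\fs)^{-1}\fa,\ \No(\fs)\xi)$$
is a Galois conjugate of $P$.

Apply this to the ideal $\fs^{-1}\cdot\gamma^{-1}\fs$, which has absolute norm $1$. We have $\No_\Phi(\gamma^{-1}\fs)=\No_{\gamma\Phi}(\fs)$, and
$$\No_\Phi(\fs)/\No_{\gamma\Phi}(\fs)=\fc/\overline\fc,\qquad\fc=\No_{M/K}(\fs).$$
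So $(\fc/\overline\fc)\cdot P$ is conjugate to $P$ for every $\fc$ that is a norm from $M$. By class field theory these norms fill a subgroup of $\Cl(K)$ of index at most $[M:K]\le(2g)!$. Its image under the surjection (\ref{H90}) has index at most $(2g)!$ in $\Cg$.
\end{proof}

\subsection{Periods in a Genus}

Fix a genus $\Gen$ and a triple $(\Phi,\fa,\xi)$ representing one of its points. Put $\fn=\No_{K/F}(\fa)$ and define
$$\iota:F\to\R^g,\qquad\iota(m)=(\xi_1\phi_1(m),\dots,\xi_g\phi_g(m)).$$
We write $|\cdot|$ for the maximum norm on $\R^g$. Taking norms in (\ref{Principal}) gives $\xi_1\cdots\xi_g\,\No\fn=D^{-1/2}$. Therefore
\begin{equation}\label{NormM}
\No(m\fn^{-1})=D^{1/2}\prod_{i=1}^g|\iota(m)_i|,
\end{equation}
and for an integral ideal $\fc$ of $F$ the lattice $\iota(\fc\fn)$ has covolume $\No\fc/X$.

The next statement is the elementary form of the Siegel--Weil formula that we need.

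\begin{prop}\label{Unfold}
For $t>0$,
$$\sum_{A\in\Gen}n(A,t)\ll\sum_{\substack{m\in\fn\cap\No_{K/F}(K^\times)\\|\iota(m)|\le t}}r(m\fn^{-1}).$$
\end{prop}
\begin{proof}
The points of $\Gen$ are the $K^1$-orbits of ideals $\fa'$ with relative norm $\fn$. The stabilizer of $\fa'$ is the group of roots of unity of $K$, which has order $O(1)$. So the left side is $O(1)$ times the number of $K^1$-orbits of pairs $(\fa',v)$ with $v\in\fa'$ and $0<\|v\|^2\le t$.

Such an orbit is determined by the element $m=v\overline v$ and the integral ideal $v\fa'^{-1}$, which has relative norm $m\fn^{-1}$. By (\ref{Length}) we have $|\iota(m)|\le t$.
\end{proof}

\section{Lattices and Character Sums}

In this section $D^{-\kappa}\le t\le1$.

\subsection{The Dual Lattice}

\begin{lemma}\label{Dual}
Let $\fc$ be an integral ideal of $F$. Every nonzero vector $u$ in the dual of $\iota(\fc\fn)$ satisfies
$$|u|\gg\frac{D^{10\kappa}}{\No\fc}\qquad\text{and}\qquad|u|^g\ge\frac{\No\fd^{1/2}}{\No\fc}.$$
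\end{lemma}
\begin{proof}
We have $u_i=\phi_i(y)/\xi_i$ for some nonzero $y\in(\fc\fn\Df_F)^{-1}$. Put $\theta=y/\xi$. Then $|u_i|=|\phi_i(\theta)|$ and $\overline\theta=-\theta$, and (\ref{Principal}) shows that $\theta\in\fc^{-1}\Df_{K/F}$. Hence
$$\prod_i|u_i|^2=\No_{K/\Q}(\theta)\ge\No\fd/\No\fc^2,$$
which gives the second bound.

The field $\Q(\theta)$ is a CM subfield of $K$, so it equals $K$. Thus $(\No\fc)\theta$ is an algebraic integer generating $K$, and its discriminant is a nonzero multiple of $D$. It follows that $D\le(2|u|\No\fc)^{2g(2g-1)}$, which is the first bound.
\end{proof}

Call $W:\R^g\to\R$ a \emph{test function of scale $t$} if it is smooth, is supported in $|x|\le5t$, and has partial derivatives of order $j$ bounded by $O_j(t^{-j})$ for all $j\ge0$. For a function $f$ on a finite abelian group, let $\widehat f$ denote its Fourier coefficients, normalized so that $\widehat f(0)$ is the mean of $f$.

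\begin{lemma}\label{Poisson}
Let $\fe$ and $\fq$ be integral ideals of $F$, let $f$ be a function on $\fe\fn/\fq\fe\fn$ with $|f|\le1$, and let $W$ be a test function of scale $t$. Then
$$\sum_{m\in\fe\fn}W(\iota m)f(m)=\frac X{\No\fe}\,\widehat f(0)\int W+O\left(X\,\frac{\No\fq}{\No\fd^{1/2}}\,\max|\widehat f|\right).$$
If $\No(\fq\fe)\le D^{5\kappa}$, the error term is also $O(D^{-1})$.
\end{lemma}
\begin{proof}
By Poisson summation the sum equals $(X/\No\fe)\sum_u\widehat f(u)\widehat W(-u)$, where $u$ runs over the dual of $\iota(\fq\fe\fn)$. For every $B$ we have $\widehat W(u)\ll_Bt^g(1+t|u|)^{-B}$. Let $s$ be the least length of a nonzero $u$. There are $O((R/s)^g)$ nonzero $u$ with $|u|\le R$, so
$$\sum_{u\ne0}|\widehat W(u)|\ll_Bt^g(ts)^{-B}\qquad\text{for every }B\ge g.$$
For the first claim take $B=g$ and use the second bound of Lemma \ref{Dual}. If $\No(\fq\fe)\le D^{5\kappa}$, the first bound of that lemma gives $ts\gg D^{4\kappa}$, and we take $B$ large.
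\end{proof}

Taking $f=1$, and $W\ge0$ equal to $1$ on $|x|\le4t$, gives
\begin{equation}\label{Count}
\#\{m\in\fc\fn\mid|\iota m|\le4t\}\ll\frac{t^gX}{\No\fc}\qquad\text{if }\No\fc\le D^{5\kappa}.
\end{equation}

\subsection{Genus Characters}

Fix a smooth $W_1:\R^g\to[0,1]$ that equals $1$ on $|x|\le1$ and is supported in $|x|\le2$. Put $W_t(x)=W_1(x/t)$.

Let $S$ be the set of odd primes $\fp\mid\fd$ with $\No\fp\le D^\kappa$. At most $g+1/\kappa$ primes dividing $\fd$ are left out, so
\begin{equation}\label{SizeS}
|S|\ge\omega-O(1).
\end{equation}
We will use the following remark several times. If an ideal composed of primes in $S$ has norm greater than $R\ge1$, then it has a divisor with norm in $(R,RD^\kappa]$.

\begin{lemma}\label{CharSum}
Let $\fq\ne\Oh_F$ be a product of distinct primes in $S$, and let $\No\fe\le D^\kappa$. Choose an isomorphism of $\Oh_F$-modules $\fe\fn/\fq\fe\fn\simeq\Oh_F/\fq$. Let $\psi$ be the function on $\fe\fn$ given by the product of the quadratic residue symbols modulo the primes of $\fq$. Then
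$$\Sigma:=\sum_{m\in\fe\fn}W_t(\iota m)\psi(m)\ll XD^{-\kappa/9}.$$
\end{lemma}
\begin{proof}
If $\No\fq\le D^{3\kappa}$, this follows from Lemma \ref{Poisson}, since $\psi$ has mean zero. Otherwise write $\fq=\fq_1\fq_2$ with $D^\kappa<\No\fq_1\le D^{2\kappa}$. Then
\begin{equation}\label{Q2}
D^\kappa<\No\fq_2\le D^{-\kappa}\No\fd.
\end{equation}
Factor $\psi=\psi_1\psi_2$ accordingly. Split $\Sigma$ into classes modulo $\fq_1\fe\fn$, on which $\psi_1$ is constant. The Cauchy--Schwarz inequality gives
$$|\Sigma|^2\le\No\fq_1\sum_{\substack{h\in\fq_1\fe\fn\\|\iota h|\le4t}}|\Sigma(h)|,$$
where
$$\Sigma(h)=\sum_{m\in\fe\fn}W_t(\iota m)W_t(\iota m+\iota h)\,f_h(m),\qquad f_h(m)=\psi_2(m)\psi_2(m+h).$$
By (\ref{Count}) there are $O(X/\No\fq_1)$ values of $h$, and $\Sigma(h)\ll X$ for each of them. Let $\fg$ be the greatest common divisor of $\fq_2$ and $h(\fe\fn)^{-1}$, with $\fg=\fq_2$ if $h=0$.

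Suppose that $\No\fg>D^{\kappa/2}$. Then $h\in\fg'\fq_1\fe\fn$ for some $\fg'\mid\fq_2$ with $D^{\kappa/2}<\No\fg'\le D^{3\kappa/2}$. Since $\No(\fg'\fq_1\fe)\le D^{5\kappa}$, (\ref{Count}) shows that there are only $O(2^\omega XD^{-\kappa/2}/\No\fq_1)$ such $h$.

Suppose that $\No\fg\le D^{\kappa/2}$. The Fourier coefficients of $f_h$ factor over the primes $\fp\mid\fq_2$. For $\fp\mid\fg$ the factor is at most $1$ in absolute value. For $\fp\nmid\fg$ it equals $-1/\No\fp$ at the zero frequency, and it is always at most $2\No\fp^{-1/2}$ in absolute value by Weil's bound. Hence
$$|\widehat{f_h}(0)|\le\frac{\No\fg}{\No\fq_2},\qquad\max|\widehat{f_h}|\le2^\omega\left(\frac{\No\fg}{\No\fq_2}\right)^{1/2}.$$
The function $W_t(x)W_t(x+\iota h)$ is a test function of scale $t$, uniformly in $h$. So Lemma \ref{Poisson} and (\ref{Q2}) give
$$\Sigma(h)\ll X\frac{\No\fg}{\No\fq_2}+2^\omega X\left(\frac{\No\fg\,\No\fq_2}{\No\fd}\right)^{1/2}\ll2^\omega XD^{-\kappa/4}.$$

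The two cases together yield $|\Sigma|^2\ll2^\omega X^2D^{-\kappa/4}$.
\end{proof}

For $m\in F^\times$ and $\fp\in S$, let $\chi_\fp(m)$ be $1$ if $m$ is a local norm from $K$ at $\fp$, and $-1$ otherwise. Define
$$\nu(m)=\prod_{\fp\in S}(1+\chi_\fp(m)).$$
Then $\nu\ge0$, and $\nu(m)=2^{|S|}$ when $m$ is a global norm.

\begin{prop}\label{Level}
If $\No\fe\le D^{\kappa/2}$, then
$$\sum_{0\ne m\in\fe\fn}W_t(\iota m)\nu(m)=\frac X{\No\fe}\int W_t+O(XD^{-\kappa/10}).$$
\end{prop}
\begin{proof}
Expand $\nu=\sum_\fq\chi_\fq$, where $\fq$ runs over the products of distinct primes in $S$ and $\chi_\fq=\prod_{\fp\mid\fq}\chi_\fp$. By Lemma \ref{Poisson}, the term $\fq=\Oh_F$ gives the main term up to $O(1)$.

Fix $\fq\ne\Oh_F$. Sort the $m$ according to the largest divisor $\fc$ of $m(\fe\fn)^{-1}$ that is composed of primes dividing $\fq$. If $\No\fc>D^{\kappa/2}$, then $m\in\fc'\fe\fn$ for one of $O(D^\eps)$ ideals $\fc'$ with $D^{\kappa/2}<\No\fc'\le D^{3\kappa/2}$. By (\ref{Count}), all these $m$ contribute $O(XD^{\eps-\kappa/2})$.

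Now fix $\fc$ with $\No\fc\le D^{\kappa/2}$. The corresponding $m$ are the elements of $\fc\fe\fn$ that generate this ideal locally at every $\fp\mid\fq$. Since $\fp$ is odd and ramified in $K$, the restriction of $\chi_\fp$ to the local units is the quadratic residue symbol. Let $\psi$ be the function of Lemma \ref{CharSum} for the ideal $\fc\fe$. Then $\chi_\fq=\pm\psi$ on these $m$, with a constant sign, and $\psi$ vanishes on the rest of $\fc\fe\fn$. So they contribute $O(XD^{-\kappa/9})$.

There are $O(D^\eps)$ choices of $\fq$ and of $\fc$, and the proposition follows.
\end{proof}

\section{Bounding Sums of $r(\fm)$}

From now on we assume that $D$ is large in terms of $g$. For $2\le y\le D$ put
$$\Pi(y)=\exp\sum_{\No\fp\le y}\frac{\chi(\fp)}{\No\fp},\qquad V(y)=\prod_{\No\fp\le y}\left(1-\frac1{\No\fp}\right).$$
By (\ref{Mertens}), both are $\gg(\log D)^{-g}$.

\subsection{The Sieve}

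The next proposition is an estimate of the type proved in \cite{Erd} and \cite{Shiu}. We give the proof because it must be uniform in $F$. Set $\eta=\kappa/40$.

\begin{prop}\label{Sieve}
Let $a(\fm)\ge0$ be defined on the nonzero integral ideals of $F$ and vanish for $\No\fm>D$. Suppose that, for some $Y>0$,
\begin{equation}\label{Hyp}
\sum_{\fe\mid\fm}a(\fm)=\frac Y{\No\fe}+O(YD^{-2\eta})\qquad\text{whenever }\No\fe\le D^\eta.
\end{equation}
Then $\sum_\fm a(\fm)r(\fm)\ll Y\,\Pi(D)$.
\end{prop}
\begin{proof}
Put $z=D^{\eta/3}$. Call an ideal $y$-rough if it has no prime factor of norm at most $y$. We first show that
\begin{equation}\label{Rough}
\sum_{\fb\ y\text{-rough}}a(\fe\fb)\ll\frac Y{\No\fe}V(y)\qquad(\No\fe\le z^2,\ 2\le y\le z).
\end{equation}
For each rational prime $p\le y$, we sift out the $\fb$ divisible by some $\fp\mid p$ with $\No\fp\le y$. This condition has density
$$\beta(p)=1-\prod_{\fp\mid p,\ \No\fp\le y}\left(1-\frac1{\No\fp}\right)\le\min\left(\frac gp,\ 1-2^{-g}\right).$$
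Let $d\le z^{1/(g+1)}$ be a product of distinct primes $p\le y$. Inclusion--exclusion expresses the joint condition for all $p\mid d$ through at most $d^g$ ideals, each of norm at most $d^g\le z$. By (\ref{Hyp}), its total weight is
$$\frac Y{\No\fe}\prod_{p\mid d}\beta(p)+O(d^gYz^{-6}).$$
These remainders sum to $O(Yz^{-5})$. The upper bound sieve of dimension $g$ and level $z^{1/(g+1)}$ (Chapter 6 of \cite{FI}) therefore bounds the left side of (\ref{Rough}) by $O(YV(y)/\No\fe+Yz^{-5})$. This proves (\ref{Rough}).

Define $B$ by $e^B=2^{1+3/\eta}$. Put $y_j=z^{1/j}$ and $J=\lfloor(\log z)/(3B)\rfloor$, so that $e^{3B}\le y_J\le e^{6B}$. Let $\fm_j$ be the largest divisor of $\fm$ composed of primes of norm at most $y_j$.

If $\No\fm_J>z$, then $\fm$ has a divisor with norm in $(z,z^2]$ that is composed of primes of norm at most $e^{6B}$. There are $(\log D)^{O(1)}$ such divisors. By (\ref{Hyp}) and the bound $r(\fm)\ll D^\eps$, these $\fm$ contribute $O(YD^\eps/z)$, which is acceptable.

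For every other $\fm$, let $j\le J$ be the least positive integer with $\No\fm_j\le z$. Let $T_j$ be the contribution of the $\fm$ with a given $j$. The ideal $\fm/\fm_j$ is prime to $\fm_j$ and has at most $\log D/\log y_j=3j/\eta$ prime factors, counted with multiplicity. Hence
$$r(\fm)\le2^{3j/\eta}\,r(\fm_j).$$
For $j=1$, (\ref{Rough}) and (\ref{Mertens}) give
$$T_1\ll YV(z)\sum_{\No\fe\le z}\frac{r(\fe)}{\No\fe}\ll Y\,\Pi(z)\ll Y\,\Pi(D).$$

Let $j\ge2$. Since $\No\fm_{j-1}>z$, we can write $\fm=\fm_j\fc\fb$. Here $\fc$ is composed of primes with norm in $(y_j,y_{j-1}]$, the ideal $\fb$ is $y_j$-rough, and $z<\No(\fm_j\fc)\le z^2$. Put $\alpha=B/\log y_j\le1/3$. Apply (\ref{Rough}) to the sum over $\fb$ and insert the factor $(\No(\fm_j\fc)/z)^\alpha\ge1$. Since $z^{-\alpha}=e^{-Bj}$, we get
$$T_j\ll2^{-j}\,YV(y_j)\sum_\fe\frac{r(\fe)}{\No\fe^{1-\alpha}}\sum_\fc\frac1{\No\fc^{1-\alpha}},$$
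where $\fe$ runs over all ideals composed of primes of norm at most $y_j$.

As $y_{j-1}\le y_j^2$, every prime that occurs here satisfies
$$\No\fp^\alpha=1+O(\log\No\fp/\log y_j).$$
Expand both sums as Euler products. Higher prime powers contribute a bounded factor, because $\alpha\le1/3$. By (\ref{Mertens}), the sum over $\fc$ is $O(1)$, and the sum over $\fe$ is
$$\ll\exp\sum_{\No\fp\le y_j}\frac{1+\chi(\fp)}{\No\fp}\le\frac{\Pi(y_j)}{V(y_j)}.$$
Finally $\Pi(y_j)\ll j^g\,\Pi(D)$, again by (\ref{Mertens}). So $T_j\ll2^{-j}j^gY\,\Pi(D)$, and we sum over $j$.
\end{proof}

\subsection{The Value $L(1,\chi)$}

\begin{theorem}[Lemma 3 and Theorem 3 of \cite{Stark}]\label{StarkThm}
Let $M\ne\Q$ be a normal number field with discriminant $d_M$. Suppose that $\zeta_M(\rho)=0$ and $|1-\rho|\le(4\log|d_M|)^{-1}$. Then $\rho$ is real and simple. Moreover, there is a field $k_0\subset M$ of degree at most $2$ such that, for every subfield $E\subset M$, one has $\zeta_E(\rho)=0$ if and only if $k_0\subset E$.
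\end{theorem}

\begin{prop}\label{LValue}
We have $L(1,\chi)\gg\Pi(D)$.
\end{prop}
\begin{proof}
Let $M$ be the normal closure of $K$, so that $\log|d_M|\ll\log D$. Suppose that $L(\rho,\chi)=0$ with $|1-\rho|\le(4\log|d_M|)^{-1}$. We have $\zeta_K(s)=\zeta_F(s)L(s,\chi)$, and $\zeta_M/\zeta_K$ is entire by the Aramata--Brauer theorem. So Theorem \ref{StarkThm} applies, and $\rho$ is a simple zero of $\zeta_K$ with $\zeta_F(\rho)\ne0$. Thus $k_0$ lies in $K$ but not in $F$. It is then an imaginary quadratic subfield of $K$, contrary to our assumption. Hence every zero $\rho$ of $L(s,\chi)$ satisfies
\begin{equation}\label{ZeroFree}
|1-\rho|\gg1/\log D.
\end{equation}

Put $s_0=1+1/\log D$. For $1\le s\le s_0$, the Hadamard factorization gives
$$\frac{L'}L(s,\chi)=\sum_\rho\mathrm{Re}\,\frac1{s-\rho}+O(\log D),$$
where $\rho$ runs over the nontrivial zeros. At $s=s_0$ the left side is $O(\log D)$ by the Euler product, so the sum is $O(\log D)$ there. By (\ref{ZeroFree}) we have $|s_0-\rho|\ll|s-\rho|$, and therefore
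$$0\le\mathrm{Re}\,\frac1{s-\rho}\ll\mathrm{Re}\,\frac1{s_0-\rho}.$$
So $L'/L\ll\log D$ on all of $[1,s_0]$, and $L(1,\chi)\gg L(s_0,\chi)$. The Euler product and (\ref{Mertens}) give $\log L(s_0,\chi)=\log\Pi(D)+O(1)$.
\end{proof}

\section{Short Periods}

\subsection{The Main Estimate}

\begin{theorem}\label{Main}
Let $g\ge2$ and $\delta=1/(1000g(2g-1))$. There is an effective constant $C=C(g)$ with the following property. Let $K$ be a CM field of degree $2g$ with no proper CM subfield. Let $\mathcal Z$ be either a genus of CM points of $K$, or the Galois orbit of a CM point of $K$ of admissible type. Then
$$\frac1{|\mathcal Z|}\sum_{A\in\mathcal Z}n(A,t)\le C\left(t^g+tD^{-\delta}\right)\qquad(0<t\le1).$$
\end{theorem}
\begin{proof}
By (\ref{Length}) and (\ref{NormM}), every CM point of $K$ satisfies
\begin{equation}\label{MinLength}
\ell(A)\ge D^{-1/(2g)}.
\end{equation}
For bounded $D$ this gives $n(A,t)\ll t^g$, so we may assume that $D$ is large.

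First let $\mathcal Z=\Gen$ be a genus. Put $t_0=D^{-\kappa/(20g)}$ and suppose that $t_0\le t\le1$. Define
$$a(\fm)=\sum_{m\fn^{-1}=\fm}W_t(\iota m)\nu(m),\qquad Y=X\int W_t\asymp t^gX.$$
By (\ref{NormM}), $a(\fm)$ vanishes for $\No\fm>D$. Since $Y\gg XD^{-\kappa/20}$, Proposition \ref{Level} gives (\ref{Hyp}). Propositions \ref{Sieve} and \ref{LValue} then yield
$$\sum_{0\ne m\in\fn}W_t(\iota m)\,\nu(m)\,r(m\fn^{-1})\ll t^gXL(1,\chi).$$
All terms are non-negative, and $W_t(\iota m)\nu(m)=2^{|S|}$ for each $m$ occurring in Proposition \ref{Unfold}. By (\ref{SizeS}) and Lemma \ref{GenusSize},
$$\sum_{A\in\Gen}n(A,t)\ll2^{-\omega}t^gXL(1,\chi)\ll t^g|\Gen|.$$

Now suppose that $t<t_0$. Consider a line spanned by a primitive vector of $\iota(\fn)$ of length $s\le t$. It contains at most $2t/s$ nonzero lattice points with $|x|\le t$, and at least $t_0/s$ with $|x|\le t_0$. Summing over such lines and using (\ref{Count}) at scale $t_0$ gives
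$$\#\{0\ne m\in\fn\mid|\iota m|\le t\}\ll t\,t_0^{g-1}X\le tXD^{-\kappa/40},$$
where the last step uses $g\ge2$. For these $m$ we have $r(m\fn^{-1})\ll D^\eps$. Also $|\Gen|\gg XD^{-\eps}$ by Lemma \ref{GenusSize} and Proposition \ref{LValue}. Since $\delta=\kappa/50$, Proposition \ref{Unfold} shows that the mean of $n(A,t)$ over $\Gen$ is $O(tD^{-\delta})$.

Finally let $\mathcal Z$ be a Galois orbit of admissible type. By Proposition \ref{Orbit}, the union of the genera that meet $\mathcal Z$ has at most $(2g)!\,|\mathcal Z|$ points. Adding the bounds for these genera finishes the proof.
\end{proof}

When $\mathcal Z$ is the Galois orbit of $A$, the mean over $\mathcal Z$ equals the mean over the embeddings of any number field of definition. So the theorem contains (\ref{IntroMain}).

\subsection{Consequences}

Let $\mu_{\mathcal Z}$ be the image in $\Ag(\C)$ of the uniform probability measure on $\mathcal Z$.

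\begin{cor}[Non-escape of mass]
For fixed $g$, the measures $\mu_{\mathcal Z}$ with $\mathcal Z$ as in Theorem \ref{Main} form a tight family. If $\mu$ is a weak-$*$ limit of a sequence of them with $D\to\infty$, then $\mu$ is a probability measure and $\mu(\ell<t)\le Ct^g$ for $0<t\le1$.
\end{cor}
\begin{proof}
If $\ell(A)<t$, then $n(A,t)\ge1$. So $\mu_{\mathcal Z}(\ell<t)\le C(t^g+tD^{-\delta})\le2Ct$. The set $\{\ell<t\}$ is open and has compact complement.
\end{proof}

\begin{cor}\label{Matrix}
For $\mathcal Z$ as in Theorem \ref{Main}, the mean of $1/\ell(A)$ over $\mathcal Z$ is bounded in terms of $g$ alone.
\end{cor}
\begin{proof}
By (\ref{MinLength}), the mean is at most
$$1+\int_{1/D}^1\mu_{\mathcal Z}(\ell<t)\frac{dt}{t^2}\le1+\frac C{g-1}+CD^{-\delta}\log D.\qedhere$$
\end{proof}

\begin{cor}\label{Heights}
Let $f_0,\dots,f_n$ be Siegel modular forms for $\mathrm{Sp}_{2g}(\Z)$ of the same even weight $w$, with rational Fourier coefficients and with no common zero on the Satake compactification. Let $K$ be as in Theorem \ref{Main} and let $A$ be a CM point of $K$ of admissible type. Then the absolute logarithmic Weil height and the stable Faltings height satisfy
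$$h\big(f_0(A):\dots:f_n(A)\big)=w\,h_F(A)+O(1),$$
with a constant depending only on the $f_i$.
\end{cor}
\begin{proof}
Choose a number field over which $A$ is defined and has good reduction everywhere. The $f_i$ are sections of the $w$-th power of the Hodge bundle. The difference $h-w\,h_F$ is the normalized sum, over all places $v$, of $\log\max_i\|f_i(A)\|_v$.

The $f_i$ generate this bundle on the generic fiber of the moduli stack, which is of finite type over $\Z$ \cite{FC}. After clearing denominators, they generate it over $\Z$ up to a cokernel killed by a fixed integer. So the finite places contribute $O(1)$.

At an embedding $\sigma$, let $\tau$ be a period matrix of $A^\sigma$ in the Siegel fundamental domain. There $\max_i|f_i(\tau)|\asymp1$, because the $f_i$ have no common zero on the compactification. So the local term is $\frac w2\log\det\mathrm{Im}\,\tau+O(1)$. The periods in $\Z^g\subset\Z^g+\tau\Z^g$ have Gram matrix $(\mathrm{Im}\,\tau)^{-1}$. Reduction theory and Minkowski's theorem give
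$$1\ll\det\mathrm{Im}\,\tau\ll\ell(A^\sigma)^{-g}.$$
Hence the local term is $O(1+1/\ell(A^\sigma))$, and Corollary \ref{Matrix} applies.
\end{proof}

\section{Examples}\label{Examples}

\subsection{$g=2$}

Let $A$ be a simple abelian surface with CM by $\Oh_K$. Then $K$ is a quartic CM field that is not biquadratic, so it has no proper CM subfield. Its Galois group is cyclic or dihedral, and it contains a $4$-cycle $\gamma$ on the embeddings whose square is complex conjugation. Every CM type has the form $\{\phi,\gamma\phi\}$, and $\gamma$ carries it to $\{\gamma\phi,\overline\phi\}$. So every type is admissible, and all the results above apply to $A$.

For instance, take $K=\Q[x]/(x^4+ax^2+5)$ with $a\ge7$. Here $F=\Q(\sqrt{a^2-20})$ varies while $\No\fd\le80$. Saving a power of the relative discriminant gives nothing for this family, but Theorem \ref{Main} is uniform in $a$.

Applied to Igusa's generators $\psi_4,\psi_6,\chi_{10},\chi_{12}$ of the ring of forms of even weight, Corollary \ref{Heights} gives
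$$h\big(\psi_4^{15}:\psi_6^{10}:\chi_{10}^6:\chi_{12}^5\big)=60\,h_F(A)+O(1)$$
at every simple principally polarized abelian surface $A$ with CM by a maximal order. The constant is absolute.

\subsection{Weyl CM Fields}

Suppose that $\Gal(M/\Q)$ contains an element $\gamma$ that exchanges one pair of embeddings $\phi,\overline\phi$ and fixes all the others. This holds for every Weyl CM field. Then $\gamma$ changes each CM type in exactly one place, so every type is admissible.

Moreover, $K$ has no proper CM subfield. If $K_0$ were one, there would be an embedding $\phi'\ne\phi,\overline\phi$ that agrees with $\phi$ on $K_0$. Applying $\gamma$ shows that $\phi'$ also agrees with $\overline\phi$ on $K_0$, which is impossible because $K_0$ has no real embedding. So Theorem \ref{Main} and its corollaries hold for the Galois orbit of every principally polarized abelian variety of dimension $g\ge2$ with CM by the maximal order of a Weyl CM field.

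\begin{thebibliography}{99}
\bibitem{Aut} P. Autissier, \emph{Un lemme matriciel effectif pour les vari\'et\'es ab\'eliennes principalement polaris\'ees}, Bull. Soc. Math. France 141 (2013).
\bibitem{CO} C.-L. Chai and F. Oort, \emph{Abelian varieties isogenous to a Jacobian}, Ann. of Math. 176 (2012).
\bibitem{CU} L. Clozel and E. Ullmo, \emph{\'Equidistribution de mesures alg\'ebriques}, Compos. Math. 141 (2005).
\bibitem{Cohen} P. B. Cohen, \emph{Hyperbolic equidistribution problems on Siegel 3-folds and Hilbert modular varieties}, Duke Math. J. 129 (2005).
\bibitem{Duke} W. Duke, \emph{Hyperbolic distribution problems and half-integral weight Maass forms}, Invent. Math. 92 (1988).
\bibitem{ELMV} M. Einsiedler, E. Lindenstrauss, Ph. Michel and A. Venkatesh, \emph{Distribution of periodic torus orbits and Duke's theorem for cubic fields}, Ann. of Math. 173 (2011).
\bibitem{Erd} P. Erd\H{o}s, \emph{On the sum $\sum_{k=1}^x d(f(k))$}, J. London Math. Soc. 27 (1952).
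\bibitem{Fal} G. Faltings, \emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern}, Invent. Math. 73 (1983).
\bibitem{FC} G. Faltings and C.-L. Chai, \emph{Degeneration of Abelian Varieties}, Springer, 1990.
\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc., 2010.
\bibitem{GZ} B. Gross and D. Zagier, \emph{On singular moduli}, J. Reine Angew. Math. 355 (1985).
\bibitem{HP} P. Habegger and F. Pazuki, \emph{Bad reduction of genus $2$ curves with CM jacobian varieties}, Compos. Math. 153 (2017).
\bibitem{HB} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. 47 (1978).
\bibitem{Kha} I. Khayutin, \emph{Joint equidistribution of CM points}, Ann. of Math. 189 (2019).
\bibitem{Lang} S. Lang, \emph{Cyclotomic Fields I and II}, Springer, 1990.
\bibitem{Mas} D. Masser, \emph{Small values of heights on families of abelian varieties}, in Lecture Notes in Math. 1290, Springer, 1987.
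\bibitem{MV} Ph. Michel and A. Venkatesh, \emph{The subconvexity problem for $\mathrm{GL}_2$}, Publ. Math. IH\'ES 111 (2010).
\bibitem{Sch} J. Schofer, \emph{Borcherds forms and generalizations of singular moduli}, J. Reine Angew. Math. 629 (2009).
\bibitem{Shi} G. Shimura, \emph{Abelian Varieties with Complex Multiplication and Modular Functions}, Princeton Univ. Press, 1998.
\bibitem{Shiu} P. Shiu, \emph{A Brun--Titchmarsh theorem for multiplicative functions}, J. Reine Angew. Math. 313 (1980).
\bibitem{Stark} H. M. Stark, \emph{Some effective cases of the Brauer--Siegel theorem}, Invent. Math. 23 (1974).
\bibitem{Ven} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
\bibitem{Zhang} S.-W. Zhang, \emph{Equidistribution of CM-points on quaternion Shimura varieties}, Int. Math. Res. Not. (2005), no. 59.
\end{thebibliography}

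\end{document}
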